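\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}

\title{Saturation for the Fusion of Symmetric Bi-Branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

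\begin{document}
\maketitle

\begin{abstract}
Symmetric bi-branes of a WZW model can be multiplied geometrically, as correspondences, and algebraically, in the Verlinde ring. In this article the two products are compared. For $\Sp(n)$ and $\Spin(2n+1)$ it is shown that a bi-brane allowed by the centre occurs in the geometrical product if and only if the Verlinde coefficient with doubled weights and doubled level is non-zero. This extends Belkale's quantum saturation theorem beyond $\SU(n)$, with the optimal factor. For the other simple groups the factor is at most six, up to a bounded shift of the level. In the limit of large level, the Kapovich--Millson saturation factor for tensor products is replaced by its square root.
\end{abstract}

\section*{Introduction}

Let $G$ be a compact, simple and simply-connected Lie group. Every dominant weight $\lambda$ of level at most $k$ determines two objects: the conjugacy class $\cC_\lambda$ of $\exp(2\pi\mathrm{i}\lambda/k)$, and a basis element of the Verlinde ring. The multiplicative structure on the basic gerbe relates them. Waldorf \cite{Wal} uses it to turn the symmetric D-brane on $\cC_\lambda$ into a symmetric bi-brane on
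\[
\mathcal B_\lambda=\{(g,h)\in G\times G \;|\; gh^{-1}\in\cC_\lambda\}.
\]
Bi-branes describe topological defect lines, and defect lines fuse according to the Verlinde rules. The expectation behind \cite{FSW,Wal} is that this fusion can be read off from the geometry of $G$. For $\SU(2)$ this was carried out by Runkel and Suszek \cite{RS}.

The first question is which bi-branes occur in a product. Let $\nu^*$ be the dual of $\nu$. The composite of the correspondences $\mathcal B_\lambda$ and $\mathcal B_\mu$ contains $\mathcal B_{\nu^*}$ if and only if
\begin{equation*}
1\in\cC_\lambda\,\cC_\mu\,\cC_\nu. \tag{$*$}
\end{equation*}
On the algebraic side, let $N_k(\lambda,\mu,\nu)$ be the multiplicity of $\nu^*$ in the fusion product of $\lambda$ and $\mu$. It vanishes unless $\lambda+\mu+\nu$ lies in the root lattice $Q$. Condition $(*)$ is known to be equivalent to $N_{dk}(d\lambda,d\mu,d\nu)>0$ for \emph{some} $d\geq1$ \cite{TW,BK2}. This leaves open whether the geometry says anything about a given level. The \emph{saturation problem} asks for a fixed $d$ that always works.

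For $\SU(n)$, Belkale has shown that one can take $d=1$ \cite{Bel}. His proof uses the Schubert calculus of Grassmannians. To my knowledge, no factor independent of the rank was known for any other series of groups. In this article we prove the following (Theorem \ref{main} and Corollary \ref{cor1}). Suppose that $\lambda+\mu+\nu\in Q$.
\begin{enumerate}
\item[(a)] For $\Sp(n)$ and $\Spin(2n+1)$, condition $(*)$ holds if and only if
\[
N_{2k}(2\lambda,2\mu,2\nu)>0.
\]
The factor $2$ cannot be replaced by $1$.
\item[(b)] For every $G$, condition $(*)$ implies $N_{dk+s}(d\lambda,d\mu,d\nu)>0$ for some $d$ that divides a coefficient of the highest root; in particular $d\leq6$. The shift $s$ is $0$ for $\SU(n)$, $\Sp(n)$ and $\Spin(2n+1)$. It is $2$ for $\Spin(2n)$, and $h^\vee-3$ for the exceptional groups, where $h^\vee$ is the dual Coxeter number.
\end{enumerate}

At large level, fusion becomes the tensor product of representations. There, Knutson and Tao proved saturation for $\SU(n)$ \cite{KT}. For general $G$, Kapovich and Millson obtained the factor $k_R^2$, where $k_R$ is the least common multiple of the coefficients of the highest root \cite{KM}. The factor $2$ was later reached for $\Sp(n)$ and $\mathrm{SO}(2n+1)$ \cite{BK1}, for $\mathrm{SO}(2n)$ \cite{Sam}, and for $\Spin(2n+1)$ \cite{HS}. The shift $s$ plays no role in this limit, and we obtain (Corollary \ref{cor3}):
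\begin{enumerate}
\item[(c)] For every $G$, the number $k_R$ is a saturation factor for tensor products. For $E_6$, $E_7$ and $E_8$ this gives $6$, $12$ and $60$ in place of $36$, $144$ and $3600$.
\end{enumerate}
The argument uses neither \cite{KT} nor \cite{Bel}, and reproves both saturation theorems. I have not been able to remove the shift for $\Spin(2n)$ and the exceptional groups. The conjecture that the factor for tensor products is $1$ for all simply-laced groups is not proved here either.

In Section \ref{sec1} we describe conformal blocks as sections over the flag variety, and identify the obstruction to saturation at a given flat connection. In Section \ref{sec2} we extract $p$-th roots of conformal blocks in characteristic $p$. This needs an anticanonical section with two properties, which is constructed in Section \ref{sec3}. Section \ref{sec4} contains the proofs of (a), (b) and (c).

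Several ideas are borrowed. The root extraction is the operator underlying Frobenius splitting, and our control of it along root subgroups is modelled on Mathieu's canonical splittings; see \cite{BrK} for both. That sections can be produced from zero-dimensional log canonical centres is a principle of birational geometry \cite{Amb}, related to Kawamata's non-vanishing conjecture \cite{Kaw}. The coefficients of the highest root enter as they do in \cite{KLM,Kum}.

\section{Geometrical and Algebraic Fusion}
\label{sec1}

We fix a maximal torus $T$ and a Borel subgroup $B\supset T$ of $G_\C$, and write $\Fl:=G_\C/B$. The simple roots are $\alpha_1,\dots,\alpha_r$, and the highest root is $\theta=\sum n_i\alpha_i$. We put $\alpha_0:=-\theta$ and $n_0:=1$. Let $P_k$ be the set of dominant weights $\lambda$ with $\langle\lambda,\theta^\vee\rangle\leq k$. For $\lambda\in P_k$ we write
\[
\lambda_i:=\langle\lambda,\alpha_i^\vee\rangle\quad(1\leq i\leq r)
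\qquad\text{and}\qquad
\lambda_0:=k-\langle\lambda,\theta^\vee\rangle .
\]

For $\nu$ dominant, $L_\nu$ is the line bundle over $\Fl$ whose space of sections $H^0(\nu)$ is the dual of the irreducible representation $V_\nu$. The canonical bundle $K$ satisfies $K^{-1}\cong L_{2\rho}$. For $0\leq i\leq r$, let $u_i(\tau)$ be the root subgroup of $-\alpha_i$. For $f\in H^0(\nu)$ we denote by $\deg_if$ the degree of the polynomial $\tau\mapsto u_i(\tau)f$. These degrees are additive under products of sections.

\begin{definition}
For $\lambda,\mu,\nu\in P_k$, the space $W_k(\lambda,\mu,\nu)$ consists of all $f\in H^0(\nu)$ of weight $\lambda-\mu^*$ with $\deg_if\leq\lambda_i$ for $0\leq i\leq r$.
\end{definition}

\begin{proposition}[\cite{FZ,FF}]
\label{FZ}
$\dim W_k(\lambda,\mu,\nu)=N_k(\lambda,\mu,\nu)$. If the condition for $i=0$ is omitted, one obtains the dimension of $(V_\lambda\otimes V_\mu\otimes V_\nu)^G$.
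\end{proposition}

We fix $\lambda,\mu,\nu\in P_k$ and consider the graded algebra
\[
R:=\bigoplus_{m\geq0}R_m,\qquad R_m:=W_{mk}(m\lambda,m\mu,m\nu)\subset H^0(m\nu).
\]
A \emph{junction} is a triple $t\in\cC_\lambda\times\cC_\mu\times\cC_\nu$ with product $1$. Thus $(*)$ says that a junction exists.

Let $\fP$ be the stack of semistable parahoric $G_\C$-torsors over $\mathbb P^1$ with weights $\lambda/k$, $\mu/k$, $\nu/k$ at three points. Equivalently, these are semistable equivariant bundles of the corresponding local types on a Galois cover of $\mathbb P^1$. Let $\cL$ be the line bundle over $\fP$ of level $k$ and weights $\lambda,\mu,\nu$. We need the following standard facts.

\begin{theorem}[\cite{LS,Tel,TW,BS,BK2}]
\label{moduli}
A junction exists if and only if $R_m\neq0$ for some $m\geq1$. In this case:
\begin{enumerate}
\item[(i)] $\bigoplus_mH^0(\fP,\cL^m)\cong R$ as graded algebras.
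\item[(ii)] $\fP$ has a good moduli space $\pi:\fP\to X$. Here $X$ is a projective variety, and a power of $\cL$ is the pullback of an ample line bundle.
\item[(iii)] The closed points of $\fP$, and so those of $X$, correspond to conjugacy classes of junctions. The automorphism group of the point $t$ is the centralizer of $t$ in $G_\C$. The centre $Z(G)$ acts trivially on $\cL$ if $\lambda+\mu+\nu\in Q$.
\end{enumerate}
\end{theorem}

The isomorphism in (i) evaluates a section on the trivial bundle, with two opposite flags fixed and the third varying in $\Fl$. By (i) and (ii), the function field $\C(X)$ consists of the quotients of elements of $R$ of equal degree. In particular, it is a subfield of $\C(\Fl)$.

The centralizer of a junction $t$ acts on the fibre of $\cL$ by a character $\chi_t$. By (ii) this character has finite order, which we denote by $d(t)$.

\begin{lemma}
\label{order}
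If $\lambda+\mu+\nu\in Q$, then $d(t)$ divides one of the numbers $n_i$. For $G=\Sp(n)$ one has $d(t)\leq2$ without this assumption.
\end{lemma}

\begin{proof}
The image of $\chi_t$ is cyclic. It is generated by $\chi_t(z)$ for some $z$ in the centralizer of $t$ in the compact group $G$. We may assume that $z$ is the exponential of a point of the fundamental alcove.

The centralizer $H$ of $z$ in $G$ is connected, and a basis of its root system is a proper subset $J$ of $\{\alpha_0,\dots,\alpha_r\}$. Since $H$ contains the entries of $t$, its centre $Z(H)$ centralizes $t$. Moreover $z\in Z(H)$. Hence the restriction of $\chi_t$ to $Z(H)$ still has order $d(t)$.

The characters of $Z(H)$ that are trivial on $Z(G)$ form the group $Q/\Z J$. It is generated by the $\alpha_i\notin J$, subject to the single relation $\sum_{\alpha_i\notin J}n_i\alpha_i=0$. Its torsion subgroup is therefore cyclic of order $\gcd\{n_i\,|\,\alpha_i\notin J\}$. This shows the first claim.

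For $\Sp(n)$, the group $H$ is a product of unitary and symplectic groups. So the component group of $Z(H)$ has exponent at most $2$.
\end{proof}

\begin{lemma}
\label{two}
Let $x\in X$ be the point of a junction $t$, and let $d:=d(t)$. There exist $m\geq1$ and non-zero elements $g_1\in R_{dm}$ and $g_2\in R_{d(m+1)}$ such that $g_1^{m+1}/g_2^m$ is a unit in the local ring $\mathcal O_{X,x}$.
\end{lemma}

\begin{proof}
Choose $e$ such that $\cL^e$ descends to a very ample bundle, and choose $g\in R_e$ not vanishing at $x$. Then $d$ divides $e$, and the open set $X_g$ where $g\neq0$ is affine.

The automorphisms of $t$ act trivially on the fibre of $\cL^d$. So $\cL^d$ has a non-zero section over the closed substack of $\fP$ defined by $t$. For a good moduli space, $\pi_*$ is exact on quasi-coherent sheaves \cite{Alp}. Hence this section extends over $\pi^{-1}(X_g)$. After multiplication by $g^j$ for large $j$, it extends to an element $g_2\in R_{d+je}$.

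Put $g_1:=g^j$ and $m:=je/d$. Then $g_2^m/g_1^{m+1}$ is regular on $X_g$ and non-zero at $x$.
\end{proof}

\section{Extraction of Roots}
\label{sec2}

Lemma \ref{two} provides elements of $R_{dp}$ for all large primes $p$. We want to pass from there to degree $d$. The argument rests on the following notion.

\begin{definition}
Let $\Omega$ be a rational form of top degree on an irreducible variety $Y$. We define by induction on $\dim Y$ what it means that $\Omega$ \emph{has a corner}. If $Y$ is a point, it means $\Omega\neq0$. Otherwise, it means that $\Omega$ has a simple pole along a prime divisor $D$ in some smooth variety birational to $Y$, and that $\Res_D\Omega$ has a corner.
\end{definition}

A corner determines a valuation $v:\C(Y)^\times\to\Z^{\dim Y}$, with the lexicographic order. Namely, we choose a local equation $y$ of $D$, write $h=y^ah'$ with $h'$ a unit along $D$, and put
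\[
v(h):=(a,v_D(h'|_D)),
\]
where $v_D$ is the valuation of the residue. We say that an anticanonical section $\sigma$ has a corner if the form $1/\sigma$ has one.

We recall the Cartier operator $C$ on forms of top degree on a smooth variety over $\Fp$; see \cite[Sec.~1.3]{BrK}. It is additive, natural under isomorphisms, and satisfies $C(h^p\eta)=h\,C(\eta)$. In local coordinates $x_1,\dots,x_N$ and for $a\in\Z^N$, one has
\begin{equation}
\label{cartier}
C\Big(x^a\,\frac{dx_1}{x_1}\cdots\frac{dx_N}{x_N}\Big)=
\begin{cases}
x^{a/p}\,\dfrac{dx_1}{x_1}\cdots\dfrac{dx_N}{x_N}&\text{if }a\in p\Z^N,\\[1ex]
0&\text{otherwise.}
\end{cases}
\end{equation}
Thus $C$ preserves regular forms. It also preserves forms with at most a simple pole along a divisor $D$, and on these it commutes with $\Res_D$.

To reduce finitely many objects over $\C$ modulo $p$, we define them over a finitely generated subring $A\subset\C$ and apply a homomorphism $A\to\Fp$. We may invert finitely many non-zero elements of $A$; such homomorphisms then still exist for all large $p$.

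\begin{lemma}
\label{nonzero}
Let $\Omega$ have a corner with valuation $v$, and let $h_1,h_2\in\C(Y)^\times$. For all large primes $p$, the reductions modulo $p$ satisfy
\[
C(h_1^ah_2^b\,\Omega)\neq0
\quad\text{ for all $a,b\geq0$ with }\quad
a\,v(h_1)+b\,v(h_2)\in p\Z^{\dim Y}.
\]
\end{lemma}

\begin{proof}
We use induction on $\dim Y$; for a point there is nothing to show. Write $h_j=y^{a_j}h_j'$ as above. We choose $A$ such that, in the reduction, $y$ remains a local equation of $D$, the $h_j'$ remain units along $D$, and $\Omega$ keeps its simple pole. These are finitely many conditions, independent of $a$ and $b$.

By assumption $aa_1+ba_2=pc$ for an integer $c$, so that
\[
C(h_1^ah_2^b\,\Omega)=y^c\,C\big(h_1'^{\,a}h_2'^{\,b}\,\Omega\big).
\]
The residue of the last factor along $D$ is $C\big((h_1'|_D)^a(h_2'|_D)^b\,\Res_D\Omega\big)$. This is non-zero by induction.
\end{proof}

Over $\Fp$, the Cartier operator defines the \emph{trace}
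\[
\Tr:H^0(\Fl,L_\nu^p\otimes K^{1-p})\to H^0(\Fl,L_\nu),
\qquad
h\,e^p\,\eta^{1-p}\mapsto e\,\frac{C(h\eta)}{\eta}.
\]
Here $e$ and $\eta$ are local generators of $L_\nu$ and $K$. The formula does not depend on them, and it remains valid for non-zero rational sections $e$ and $\eta$. The trace is additive, it satisfies $\Tr(c^pF)=c\,\Tr(F)$ for scalars $c$, and it commutes with the action of the group.

\begin{lemma}
\label{degree}
Let $b\geq0$ and $\delta\geq2$ be integers. If $\deg_iF\leq pb+(p-1)\delta$, then $\deg_i\Tr(F)\leq b+\delta-2$.
\end{lemma}

\begin{proof}
We first show that $\Tr(F')=0$ whenever $\deg_iF'\leq p-2$. Let $U$ be a maximal unipotent subgroup containing $u_i$. Its open orbit in $\Fl$ is an affine space with coordinates $x_1,\dots,x_N$, on which $u_i$ acts by translation of $x_1$. Over this orbit we choose $e$ to be $U$-invariant, and we put $\eta=dx_1\cdots dx_N$. Then $F'=h\,e^p\eta^{1-p}$ for a polynomial $h$ of degree at most $p-2$ in $x_1$. By \eqref{cartier}, $C(h\eta)=0$.

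Now write $u_i(\tau)F=\sum_l\tau^lF_l$. The group law of $u_i$ shows that $\deg_iF_l\leq\deg_iF-l$. By equivariance,
\[
u_i(\tau^p)\Tr(F)=\sum_l\tau^l\,\Tr(F_l).
\]
Hence the coefficient of $\tau^j$ in $u_i(\tau)\Tr(F)$ is $\Tr(F_{pj})$. For $j\geq b+\delta-1$ we have
\[
\deg_iF_{pj}\leq pb+(p-1)\delta-p(b+\delta-1)=p-\delta\leq p-2,
\]
and so this coefficient vanishes.
\end{proof}

We return to characteristic zero.

\begin{proposition}
\label{root}
Let $\sigma\in H^0(\Fl,K^{-1})$ be $T$-invariant and have a corner with valuation $v$. Put $\delta_i:=\max(2,\deg_i\sigma)$. Let $\beta$ be a weight, $\nu$ a dominant weight, and $b_0,\dots,b_r\geq0$ and $m\geq1$ integers. Suppose that $g_1\in H^0(m\nu)$ and $g_2\in H^0((m+1)\nu)$ are non-zero of weights $m\beta$ and $(m+1)\beta$, and that
\[
\deg_ig_1\leq mb_i,\qquad\deg_ig_2\leq(m+1)b_i,\qquad v(g_1^{m+1}/g_2^m)=0.
\]
Then there is a non-zero $f\in H^0(\nu)$ of weight $\beta$ with $\deg_if\leq b_i+\delta_i-2$ for all $i$.
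\end{proposition}

\begin{proof}
Fix a non-zero $e\in H^0(\nu)$, and put $h_1:=g_1/e^m$ and $h_2:=g_2/e^{m+1}$. We have $(m+1)v(h_1)=m\,v(h_2)$. With the integral vector $w:=v(h_2)-v(h_1)$, this means
\[
v(h_1)=mw\qquad\text{and}\qquad v(h_2)=(m+1)w.
\]
Let $p$ be a large prime, and write $p=am+b(m+1)$ with $a,b\geq0$. We reduce modulo $p$ and consider
\[
\bar f:=\Tr\big(g_1^ag_2^b\,\sigma^{p-1}\big)=e\,\sigma\cdot C(h_1^ah_2^b/\sigma).
\]
Since $a\,v(h_1)+b\,v(h_2)=pw$, Lemma \ref{nonzero} shows that $\bar f\neq0$. The section $g_1^ag_2^b\sigma^{p-1}$ has weight $p\beta$, so $\bar f$ has weight $\beta$. Its degrees are at most $pb_i+(p-1)\delta_i$, so Lemma \ref{degree} gives $\deg_i\bar f\leq b_i+\delta_i-2$.

It remains to lift $\bar f$. The flag variety, the bundle $L_\nu$ and the root subgroups are defined over $\Z$, and for large $p$ the sections of $L_\nu$ commute with reduction. The conditions on the weight and the degrees form a finite system of integral linear equations which does not depend on $p$. It has a non-zero solution in every large characteristic. Hence it has one over $\C$.
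\end{proof}

\section{Anticanonical Sections}
\label{sec3}

By Proposition \ref{root}, nothing is lost along a root on which $\sigma$ has degree at most two. We now look for sections with this property along all $r+1$ roots at once. We put
\[
s(G):=
\begin{cases}
0&\text{for }\SU(n),\ \Sp(n)\text{ and }\Spin(2n+1),\\
2&\text{for }\Spin(2n),\ n\geq4,\\
h^\vee-3&\text{for the exceptional groups.}
\end{cases}
\]

\begin{proposition}
\label{sigma}
There is a $T$-invariant section $\sigma\in H^0(\Fl,K^{-1})$ which has a corner and satisfies
\[
\deg_0\sigma\leq2+s(G)\qquad\text{and}\qquad\deg_i\sigma\leq2\quad(1\leq i\leq r).
\]
\end{proposition}

The proof occupies the next two subsections. We use the following observation. Let $f_+$ and $f_-$ be extremal weight vectors of weights $\eta$ and $-\eta$. One of them is at the top of its $\alpha_i$-string, and the other is at the bottom of its own. Hence
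\begin{equation}
\label{pair}
\deg_i(f_+f_-)=|\langle\eta,\alpha_i^\vee\rangle|.
\end{equation}

\subsection{Products of Extremal Vectors}

For $\xi$ in the Weyl orbit of $\rho$, let $\sigma_\xi$ be the product of the extremal vectors in $H^0(\rho)$ of weights $\xi$ and $-\xi$. It is a $T$-invariant anticanonical section.

\begin{lemma}
\label{rich}
The section $\sigma_\xi$ has a corner.
\end{lemma}

\begin{proof}
The Weyl group permutes these sections up to scalars, so we may take $\xi=\rho$. One factor is then a $B$-eigenvector. The other, say $f$, does not vanish at the $B$-fixed point.

Let $q:Z\to\Fl$ be a Bott--Samelson resolution. Its boundary divisors $Z_1,\dots,Z_N$, where $N=\dim\Fl$, meet transversally in one point, which lies over the $B$-fixed point. By \cite[Prop.~2.2.2]{BrK},
\[
K_Z^{-1}\cong\mathcal O(Z_1+\dots+Z_N)\otimes q^*L_\rho.
\]
So there is a form on $Z$ with divisor $-\sum Z_j-\mathrm{div}(q^*f)$, and it clearly has a corner. On the complement of the $Z_j$, which is the open Schubert cell, it has the same divisor as $1/\sigma_\rho$. This cell is an affine space, so the two forms agree up to a constant.
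\end{proof}

We choose $\xi$ such that its coordinates first rise and then fall in steps of two. In the usual coordinates $\epsilon_j$, with simple roots $\epsilon_1-\epsilon_2,\epsilon_2-\epsilon_3,\dots$, the choices are:
\[
\begin{array}{l|l|c}
G&\xi&|\langle\xi,\theta^\vee\rangle|\\\hline
\SU(n)&(0,2,4,\dots,5,3,1)\ \text{modulo }(1,\dots,1)&1\\
\Sp(n)&(2,4,6,\dots,5,3,1)&2\\
\Spin(2n)&(1,3,5,\dots,4,2,0)&4\\
\text{exceptional}&\rho&h^\vee-1
\end{array}
\]
In every case $|\langle\xi,\alpha_i^\vee\rangle|\leq2$ for $1\leq i\leq r$. By \eqref{pair} and Lemma \ref{rich}, this proves Proposition \ref{sigma} for these groups, including $\Spin(3)=\SU(2)$ and $\Spin(5)=\Sp(2)$.

\subsection{The Odd Spin Groups}

Here we keep the extremal vectors for the first $n-1$ fundamental weights, and replace the two spinor factors by a determinant.

Let $V$ be a non-degenerate quadratic space of dimension $2n+1$. Its flag variety $\Fl(V)$ consists of isotropic flags $F_1\subset\dots\subset F_n$, and
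\[
K^{-1}\cong(\det F_1^*)^2\otimes\dots\otimes(\det F_{n-1}^*)^2\otimes\det F_n^*.
\]
For linear forms $l_1,\dots,l_j$ on $V$, we write $[l_1\cdots l_j]$ for the section of $\det F_j^*$ defined by their wedge product.

We decompose $V$ orthogonally into hyperbolic planes $H_1,\dots,H_n$ and a line. Let $x_j,y_j$ be isotropic coordinates on $H_j$. We distribute the planes alternately between two summands:
\[
V=A'\perp A,\qquad H_1,H_3,\dots\subset A',\qquad H_2,H_4,\dots\subset A.
\]
The line goes to the summand which does not contain $H_n$. Then $\dim A=n$ and $\dim A'=n+1$. Let $\omega_A$ be the section of $\det F_n^*$ given by the determinant of the projection $F_n\to A$. We define
\begin{equation}
\label{odd}
\sigma_V:=\omega_A\cdot\prod_{j=1}^{n-1}[x_1\cdots x_j]\,[y_1\cdots y_j].
\end{equation}

\begin{lemma}
The section $\sigma_V$ has a corner.
\end{lemma}

\begin{proof}
We use induction on $n$, starting from the point $n=0$. Let $V':=H_1^\perp=A\perp A''$, where $\dim A''=n-1$. For $0\leq j\leq n-1$, the flags with $F_j\subset V'$ form a smooth irreducible subvariety $Y_j$, and $Y_0=\Fl(V)$.

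Let $1\leq j\leq n-1$. Over $Y_{j-1}$, the line $F_j/F_{j-1}$ varies in the quadric of
\[
F_{j-1}^\perp/F_{j-1}=H_1\perp V_j',\qquad\dim V_j'=2(n-j)+1\geq3.
\]
The forms $x_1$ and $y_1$ define sections of $(F_j/F_{j-1})^*$, and these cut out $Y_j$ transversally. Over $Y_{j-1}$ we have, up to signs,
\[
[x_1\cdots x_j]=x_1\cdot[x_2\cdots x_j]
\qquad\text{and}\qquad
[y_1\cdots y_j]=y_1\cdot[y_2\cdots y_j],
\]
where the shorter brackets are evaluated on $F_{j-1}$. Neither the shorter brackets nor the later factors of \eqref{odd} vanish identically on $Y_j$. We can therefore take two successive residues, along $x_1=0$ and along $y_1=0$. By adjunction, the result is the inverse of the anticanonical section of $Y_j$ obtained by cancelling $x_1y_1$.

After $2(n-1)$ residues we arrive at $Y_{n-1}$, with the section
\[
\omega_A\cdot\prod_{j=2}^{n-1}[x_2\cdots x_j]\,[y_2\cdots y_j].
\]
The variety $Y_{n-1}$ is a conic bundle over $\Fl(V')$. Indeed, if $E$ is the orthogonal complement of $F_{n-1}$ in $V'$, then $F_n/F_{n-1}$ is an isotropic line in $H_1\perp(E/F_{n-1})$. Let $\zeta$ be the projection of this line to $E/F_{n-1}$. The projection to $A$ kills $H_1$, and so
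\[
\omega_A=\zeta\cdot\det(E\to A).
\]
The section $\zeta$ has simple zeros along two sections of the conic bundle, given by the two isotropic lines of $H_1$. We take the residue along one of them.

Finally, the transpose of $E\to A$ is the map $A\to V'/F_{n-1}$. Its determinant agrees up to a sign with that of $F_{n-1}\to V'/A=A''$. So the last residue is a non-zero multiple of $1/\sigma_{V'}$, formed with the planes $H_2,\dots,H_n$ and the decomposition $V'=A\perp A''$. It has a corner by induction.
\end{proof}

Now let $n\geq3$, and consider the weight
\[
\xi=(0,2,4,\dots,5,3,1),
\]
whose coordinates are $0,\dots,n-1$. We let $H_j$ be the sum of the weight spaces $\pm\epsilon_a$ of $V$, where $a$ is the position with $\xi_a=n-j$. We choose $x_j$ and $y_j$ dual to the weight vectors of $\epsilon_a$ and $-\epsilon_a$. Then $\sigma_V$ is $T$-invariant.

The two brackets of length $j$ are extremal vectors of opposite weights $\pm\eta_j$. The $\eta_j$ lie in one closed Weyl chamber, and their sum is $\xi$. By \eqref{pair}, the product of all brackets has degree $|\langle\xi,\alpha_i^\vee\rangle|$. Recall that $\theta^\vee=\epsilon_1+\epsilon_2$ and $\alpha_n^\vee=2\epsilon_n$. So this degree is $2$ for all $i$, with one exception: it is $1$ for $i=c$, where $c\geq2$ is the number of even coordinates of $\xi$.

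One of the summands $A$, $A'$ is spanned by the weight spaces $\pm\epsilon_1,\dots,\pm\epsilon_c$. For $i\neq c$, the root subgroup $u_i$ preserves both summands, so $\deg_i\omega_A=0$. The subgroup $u_c$ changes exactly one coordinate of $A$, linearly in $\tau$, so $\deg_c\omega_A=1$. Hence $\deg_i\sigma_V=2$ for all $0\leq i\leq n$. This completes the proof of Proposition \ref{sigma}.

\section{Applications}
\label{sec4}

\subsection{Fusion Rules}

\begin{theorem}
\label{main}
Let $\lambda,\mu,\nu\in P_k$ satisfy $1\in\cC_\lambda\cC_\mu\cC_\nu$. Then there is a junction $t$ such that
\[
N_{dk+s(G)}(d\lambda,d\mu,d\nu)>0\qquad\text{for }d=d(t).
\]
If $\lambda+\mu+\nu\in Q$, then $d$ divides a coefficient of the highest root.
\end{theorem}

\begin{proof}
Let $\sigma$ be the section of Proposition \ref{sigma}, and let $v$ be the valuation of its corner. We restrict $v$ to the subfield $\C(X)\subset\C(\Fl)$. Since $X$ is projective, this restriction has a centre on $X$. Choose a closed point $x$ in the closure of the centre. Then $\mathcal O_{X,x}$ is contained in the valuation ring, and so $v$ vanishes on its units.

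Let $t$ be a junction belonging to $x$, and let $d=d(t)$. Lemma \ref{two} gives $g_1\in R_{dm}$ and $g_2\in R_{d(m+1)}$ with $v(g_1^{m+1}/g_2^m)=0$. We apply Proposition \ref{root} to the dominant weight $d\nu$, with $\beta=d(\lambda-\mu^*)$ and $b_i=d\lambda_i$. It yields a non-zero $f\in H^0(d\nu)$ of weight $d(\lambda-\mu^*)$ such that
\[
\deg_0f\leq dk+s(G)-\langle d\lambda,\theta^\vee\rangle
\qquad\text{and}\qquad
\deg_if\leq d\lambda_i\quad(1\leq i\leq r).
\]
In other words, $f\in W_{dk+s(G)}(d\lambda,d\mu,d\nu)$. The claims follow from Proposition \ref{FZ} and Lemma \ref{order}.
\end{proof}

\begin{corollary}
\label{cor1}
Let $G=\Sp(n)$ or $G=\Spin(2n+1)$, and let $\lambda,\mu,\nu\in P_k$. In the second case assume that $\lambda+\mu+\nu\in Q$. Then
\[
1\in\cC_\lambda\cC_\mu\cC_\nu\quad\Longleftrightarrow\quad N_{2k}(2\lambda,2\mu,2\nu)>0.
\]
\end{corollary}

\begin{proof}
One direction is part of Theorem \ref{moduli}. For the other, we have $s(G)=0$, and $d(t)\leq2$ by Lemma \ref{order}. So $R_1\neq0$ or $R_2\neq0$. Since $R$ is a domain, $R_2\neq0$ in both cases.
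\end{proof}

For $\SU(n)$ all $n_i$ are $1$, and Theorem \ref{main} is Belkale's theorem. For the other groups a factor is needed in general.

\begin{example}
Let $G=\Spin(m)$ with $m\geq7$, let $k=2$, and let $\lambda=\mu=\nu=\theta$. The class $\cC_\theta$ contains the elements $\pm e_ae_be_ce_d$ of the Clifford algebra, for distinct indices. Since
\[
(e_1e_2e_3e_4)(e_3e_4e_5e_6)=\pm e_1e_2e_5e_6,
\]
a junction exists. On the other hand, $W_2(\theta,\theta,\theta)$ consists of the elements of the Cartan subalgebra killed by all $\alpha_i$ with $i\neq2$, including $\alpha_0$. These roots are a basis of its dual, so $N_2(\theta,\theta,\theta)=0$. Hence the factor $1$ fails at finite level, even for the simply-laced groups $\Spin(2n)$. For $\Sp(n)$ it fails already for tensor products \cite{KLM}.
\end{example}

The characters $\chi_t$ give a sharper criterion, with no change of weights or level.

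\begin{corollary}
Let $G$ be $\SU(n)$, $\Sp(n)$ or $\Spin(2n+1)$, and suppose that a junction exists. If $\chi_t$ is trivial for all junctions $t$, then $N_k(\lambda,\mu,\nu)>0$. If $\chi_t$ is trivial for no junction, then $N_k(\lambda,\mu,\nu)=0$.
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{main} with $d=1$. For the second, let $f\in R_1$ be non-zero. A power of $f$ descends to $X$, so $f$ is non-zero at some closed point $t$ of $\fP$. This forces $\chi_t=1$.
\end{proof}

\begin{remark}
The shift $s(G)$ enters only through Proposition \ref{sigma}. For each remaining group, a single $T$-invariant anticanonical section with a corner and with all $r+1$ degrees at most two would remove it.
\end{remark}

\subsection{Tensor Products}

\begin{corollary}
\label{cor3}
Let $G$ be any compact, simple and simply-connected Lie group. Let $\lambda,\mu,\nu$ be dominant weights with $\lambda+\mu+\nu\in Q$, and suppose that $(V_{m\lambda}\otimes V_{m\mu}\otimes V_{m\nu})^G\neq0$ for some $m\geq1$. Then
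\[
(V_{d\lambda}\otimes V_{d\mu}\otimes V_{d\nu})^G\neq0
\]
for some $d$ dividing a coefficient of the highest root. The same holds for all multiples of $d$, and in particular for $k_R=\mathrm{lcm}(n_1,\dots,n_r)$.
\end{corollary}

\begin{proof}
For large $k$, the condition for $i=0$ in the definition of $W_{mk}(m\lambda,m\mu,m\nu)$ is empty. By Proposition \ref{FZ} we then have $R_m\neq0$, so that a junction exists at level $k$. Theorem \ref{main} provides a non-zero element of $W_{dk+s(G)}(d\lambda,d\mu,d\nu)$. By Proposition \ref{FZ} it defines a non-zero invariant, and its powers define invariants for the multiples of $d$.
\end{proof}

\end{document}
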